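# Exact distance oracles for planar digraphs with near-linear preprocessing and polylogarithmic query time

Claude

*Autonomous unpublished manuscript*

## 1. Results

The best known exact distance oracles for planar graphs are due to Charalampopoulos, Gawrychowski, Long, Mozes, Pettie, Weimann and Wulff-Nilsen [1, 2]. For parameters $m,k$, they use $O(mk\,n^{1+1/m+1/k})$ space and $O(2^mk\log^2n\log\log n)$ query time. Mozes and Prigan [3] showed how to build them in $n^{1+o(1)}$ time. Their main theorem gives $n^{1+o(1)}$ preprocessing time and space with $\log^{2+o(1)}n$ query time.

In this tradeoff, polylogarithmic queries cost $n^{1+\Omega(1/\log\log n)}$ space, and $\tilde O(n)$ space costs $2^{\Omega(\log n/\log\log n)}$ query time. Here $\tilde O$ hides factors $\log^{O(1)}n$. Long and Pettie [2] call it the main open question in the area whether $\tilde O(n)$ space and $\tilde O(1)$ query time can be achieved together. We achieve both, with $\tilde O(n)$ preprocessing.

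**Theorem 1.** Given an $n$-vertex planar digraph with real arc lengths and no negative cycle, one can deterministically build in $\tilde O(n)$ time an exact distance oracle of size $O(n\log^5n)$ with query time $O(\log^7n)$.

**Theorem 2.** For undirected planar graphs with nonnegative lengths, one can deterministically build in $\tilde O(n)$ time an exact distance oracle of size $O(n\log^2n)$ with query time $O(\log^2n)$.

Theorem 1 replaces every subpolynomial factor in [3] by a polylogarithmic one, although its query exponent is larger than $2+o(1)$. For undirected graphs, Theorem 2 improves all three bounds of [3]. Size is counted in words. Lengths are only added, subtracted and compared.

**The idea.** A distance across a separator has the form $\min_s f_u(s)+g_v(s)$. We binary search for $s$. Relative to an interval of the separator, the vertices on either side fall into few classes, and we store one constant-size certificate per class. On the side of $v$, the certificate is built for the largest distance vector in the class. On the side of $u$, it is built for a lower bound on the class. Together, the two certificates either discard half of the interval or discard all other intervals. Sections 3–5 develop this search. Sections 6 and 7 deal with directed paths that cross the separator many times.

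Excluding one of three groups of sites by a Voronoi vertex comes from [4], and keeping two candidates appears in [2]. The contraction hierarchy is essentially that of [5], and the outer recursion follows Thorup [6].

## 2. Conventions and tools

A *geodesic* is a shortest path. Lengths are vectors of constant dimension, compared lexicographically. A *huge* length uses a new first coordinate, and a *tiny* length uses a new last coordinate.

We make geodesics unique as in [7]. Draw each arc as its own edge and fix a spanning tree. Let $z(e)$ be $0$ on the tree, and otherwise the signed number of faces enclosed by the fundamental cycle of $e$. Append $(1,z(e))$ to the length of $e$. The signed sum of $z$ around a simple cycle is, up to sign, the number of enclosed faces, so it is nonzero. Hence geodesics are unique in every subgraph.

We use three published results.

* **Reweighting [8].** A potential making all lengths nonnegative can be found in $\tilde O(n)$ time.
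* **Separators [9].** Given a rooted spanning tree of a planar graph, one can find in linear time two root paths whose removal leaves components with at most $2/3$ of the vertices.
* **Multiple-source shortest paths (MSSP) [10].** Consider a strongly connected plane digraph of size $N$ with nonnegative lengths and unique geodesics. As the source moves around the outer face, the shortest-path tree undergoes $O(N)$ parent changes. They can be listed in $O(N\log N)$ time.

## 3. Distances from a face

### 3.1 Disks

Let $K$ be a plane digraph of size $N$ with terminals $t_1,\dots,t_\sigma$ in order on its outer face, each reaching every vertex. Opposite arcs share an edge. The vertices of $K$ are called *old*.

Surround $K$ by a cycle of new vertices, called *sites*, numbered $\frac12,1,\frac32,\dots,\sigma+\frac12$. Integer site $i$ has a zero-length arc to $t_i$. Each half-integer site has a zero-length arc to a neighbouring terminal. Triangulate the inner faces, so that every edge added outside $K$ is incident to a site. Give all other new arcs, and all missing reverse arcs, a huge length $W$. We apply the perturbation of Section 2 only to choose among tied paths.

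The result is an *out-disk*. For a vertex $y$ and a site $s$, put $g_y(s)=d(s,y)$. If $y$ is a site other than $s$, this is $W$ plus lower-order terms. Reversing all directions gives an *in-disk*, for which we write $f_y(s)=d(y,s)$. Sections 3 and 4 apply to both.

A *point* is a function $w=\min_y(g_y+b_y)$, where $y$ ranges over some of the vertices of one inner triangle and the $b_y$ are constants. The following property is known for vertices [11, 12].

**Lemma 3.** Let $\Delta=w-w'$ for points $w,w'$. If the sites $s_1,s_2,s_3,s_4$ are in weak cyclic order, then
$$\min(\Delta(s_1),\Delta(s_3))\le\max(\Delta(s_2),\Delta(s_4)).$$

*Proof.* Suppose not, and shift $w'$ so that the right side is $0$. Extend $w$ to every vertex $x$ by $w(x)=\min_y(d(x,y)+b_y)$, and likewise $w'$. Call $x$ blue if $w(x)\le w'(x)$, and red otherwise.

Geodesics realizing $w(s_2)$ and $w(s_4)$ are entirely blue, and they end at equal or adjacent vertices. So a blue path joins $s_2$ to $s_4$. Likewise, a red path joins $s_1$ to $s_3$. These paths must meet, a contradiction. ∎

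### 3.2 Classes

Fix a balanced binary tree on $\{1,\dots,\sigma\}$ and call its nodes *intervals*. The children of $I$ are $I^-$ and $I^+$, in increasing order. Let $\bar I$ be the set of sites from $\min I-\frac12$ to $\max I+\frac12$.

A vertex is an *$I$-root* if it belongs to $\bar I$, or if its parent arc is not the same in all shortest-path trees with source in $\bar I$. Every other vertex follows these common parent arcs to a root. This partitions the vertices into trees, called *classes*. Old vertices have old roots. If $y$ has root $\rho$, then all geodesics from $\bar I$ to $y$ pass through $\rho$. Thus
$$g_y-d(\rho,y)\le g_\rho,\qquad\text{with equality on }\bar I.\tag{1}$$

Classes only merge as we descend the tree. Let $n_I$ be their number. By MSSP, the sum of $n_I$ over any one depth is $O(N)$.

Every root stores its root in each child interval and the length of the connecting path. Every vertex does the same for the top interval. For this purpose, the three sites of a leaf count as its children. These data occupy $O(N\log N)$ words and are computed top-down in $\tilde O(N)$ time. They express each geodesic from a site as $O(\log N)$ connecting paths, so $g_y(s)$ can be evaluated in $O(\log N)$ time.

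During preprocessing we also use three operations on $\Delta=g_y-g_{y'}$, each taking $\tilde O(1)$ time.

1. *Find the next nonzero increment from a given site.* Name the increment sequences of the $I$-roots on $\bar I$ bottom-up, by sorting the pairs of names in the children. Then search the tree by comparing names.
2. *Maximize or minimize on an arc.* If $\Delta$ is nonconstant, find adjacent sites with $\Delta(s_0)<\Delta(s_1)$. Read the cycle from $s_1$ away from $s_0$. By Lemma 3, the values weakly rise, fall, and rise to $\Delta(s_0)$. A site precedes the first maximizer exactly when its value is at least $\Delta(s_1)$ and the next nonzero increment is positive. Binary search therefore finds a global maximizer. The maximum on an arc is attained there or at an endpoint. Minima are symmetric.
3. *Split a minimum of $O(1)$ shifted vertex functions into $O(1)$ arcs, on each of which one term is smallest.* Binary search on the two monotone arcs of each pairwise difference.

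No class $P$ can *enclose* another class $P'$, meaning that $P'$ contains no site and every path from a site to $P'$ meets $P$. Otherwise all geodesics from $\bar I$ to the root of $P'$ would pass through the root of $P$, and would share their last arc.

A *junction* is an inner triangle meeting three classes. A triangle meeting exactly two classes has exactly two edges between them. Crossing such triangles groups the edges between different classes into dual paths, called *strips*. A strip cannot close up, since one class would then enclose the other. So strips end at junctions or at the outer face.

Classes are connected, so by Euler's formula there are $O(n_I)$ junctions and strips. We compute them top-down, keeping only the two end edges of each strip. This is possible because a child's strips are concatenations of its parent's strips through former junctions.

### 3.3 A lower bound for a class

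Let $P$ be a class with an old root $\rho$. Call $P$ *exposed* if it contains a site outside $\bar I$, or shares a junction with such a site. For any vertex $z$, put
$$\kappa(z)=\max_{s\in\bar I}\,(g_\rho(s)-g_z(s)).$$
For unexposed $P$, let $Z$ consist of $\rho$ and the old vertices of the junctions meeting $P$. Define
$$\hat g=\min_{z\in Z}\,(g_z+\kappa(z)).$$
In an in-disk we write $\hat f$. The sets $Z$ have total size $O(n_I)$. Every junction used contains a vertex of $P$, so $\hat g$ is a minimum of points that all equal $g_\rho$ on $\bar I$.

**Lemma 4.** For every $y\in P$, we have $\hat g\le g_y-d(\rho,y)$, with equality on $\bar I$.

*Proof.* Equality on $\bar I$ follows from (1). Fix a site $o\notin\bar I$. Put $\psi(x)=g_x(o)+\kappa(x)$ and $U=\{x:\psi(x)\le\psi(y)\}$. Note that $\kappa(y)=-d(\rho,y)$.

By the triangle inequality, $\psi$ does not increase when we move to the parent in the shortest-path tree of $o$. It also does not increase when we move to a child in a class tree. Hence $U$ contains the geodesic from $o$ to $y$, and the complement of $U$ is closed under taking ancestors in class trees.

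It suffices to find a vertex of $U$ on a junction meeting $P$. Such a vertex is old, because $P$ is unexposed and $\psi$ is huge on the sites of $\bar I$.

Suppose there is none. The geodesic from $o$ enters $P$ by an edge $e$ from some class $P'$. Since $P$ contains no site, the strip through $e$ ends at junctions. So its end edges $e_1,e_2$ avoid $U$. Join them by the tree paths in $P$ and in $P'$. This gives a cycle $C$ that avoids $U$.

The edge $e$ is connected to $o$ within $U$, so it lies outside $C$. The strip meets $C$ only at its ends, so the whole strip lies outside $C$.

We now have three internally disjoint curves between the midpoints of $e_1$ and $e_2$: the strip, the curve through $P$, and the curve through $P'$. The outer face lies between the strip and one of the other two, say the curve through $P$. These two curves then separate $P'$ from the outer face, and every graph path meeting them meets $P$. So $P$ encloses $P'$. In the other case $P'$ encloses $P$. Both are impossible. ∎

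## 4. Certificates

Let $\omega$ assign weights to the integer sites. Weights may be infinite, but not all of them are. A *probe* at an old vertex $y$ returns the minimum of $\omega+g_y$ and a minimizer.

**Lemma 5.** Let $I$ be a non-leaf interval. After $\tilde O(n_I)$ preprocessing independent of $\omega$, one can build an $O(1)$-word *certificate* for $(I,\omega)$ using $O(\log^2N)$ probes and $\tilde O(1)$ time. Given an old $I$-root $\rho$, and $O(1)$ words stored with it, the certificate gives one of these answers in constant time:

* **Not $I'$**, for a child $I'$ of $I$. Then $\omega+g_\rho$ has a minimizer outside $I'$.
* **Inside.** Then the class of $\rho$ is unexposed. Moreover, $\omega+\hat g$ has a minimizer in $I$, and so does $\omega+g_y$ for every $y$ in the class.

*Proof.* Give the half-integer sites, and the sites of infinite weight, a huge weight $W'\ll W$. This does not change the minimizers at old vertices. At a site $y$, the unique minimizer of $\omega+g_y$ is $y$. So $O(1)$ probes give $\mu(w)=\min(\omega+w)$ and a minimizer for any point $w$.

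Write $\bar I=[p,q]$, and let $m$ be the half-integer site between the children. Colour the sites $L=(p,m]$, $R=(m,q)$, and $O$ for the rest. A colour is *excluded* for a point $g$ if $\omega+g$ has a minimizer of another colour.

We will name a colour that is excluded for every point differing from $g_\rho$ by a constant on $\bar I$. Excluding $L$ or $R$ gives the first kind of answer. Excluding $O$ gives the second. Indeed, suppose the class were exposed through a site $o$. Then $g_o+\kappa(o)$, or its minimum with $g_x+\kappa(x)$ for a class member $x$ on the shared junction, would be such a point. Its unique minimizer is $o\in O$, since $\kappa(o)=-W$ up to lower-order terms.

The *level* of a point is $\phi(w)=w(p)-w(m)$. Call $w$ *tied of type $R$* if $\omega+w$ has minimizers in both $L$ and $R$. Define *tied of type $O$* likewise, with $L$ and $O$.

**Step 1: a test from one tied point.** Let $w$ be tied of type $R$, with minimizers $l\in L$ and $r\in R$. Let $g$ be a point with $\phi(g)\ge\phi(w)$, and put $\Delta=g-w$. Thus $\Delta(p)\ge\Delta(m)$. Assume that $\Delta$ is nonconstant on $[p,m]$.

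If $x$ minimizes $\omega+w$ and $\Delta(x)\le\Delta(s)$, then $x$ is at least as good as $s$ for $\omega+g$. A *dip* is a site of $[p,m]$ at which $\Delta$ is below both end values. If there is no dip, then $\Delta\ge\Delta(m)$ on $[p,m]$, with strict inequality at some site $l'$. There are three cases.

* *No dip, and $\Delta(q)\le\Delta(m)$.* Lemma 3 for $l',m,r,q$ gives $\Delta(r)\le\Delta(m)$. So $L$ is excluded.
* *No dip, and $\Delta(q)>\Delta(m)$.* Lemma 3 for $l',m,q,o$ gives $\Delta(o)>\Delta(m)$ for every $o\in O$.
* *A dip $x$.* Lemma 3 for $p,x,m,o$ gives $\Delta(o)\ge\Delta(m)$ for every $o\in O$.

In the last two cases, Lemma 3 for $l,m,r,o$ gives $\min(\Delta(l),\Delta(r))\le\Delta(o)$. So $O$ is excluded.

Exchanging $p$ with $m$ and $R$ with $O$ gives a test from a tied point of type $O$, valid when $\phi(g)\le\phi(w)$. Both tests use only $\Delta$ on $\bar I$, up to a constant.

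A dip exists exactly when the first nonzero increment, read inward from some endpoint of least value, is negative. Sufficiency is clear. For necessity, a rise from that endpoint before the dip forces the two end values to be equal, by Lemma 3. Initial rises from both ends then contradict Lemma 3.

For each root, store its values at $p,m,q$ and the lexicographic ranks of its increment sequences on $[p,m]$ and $[m,q]$, read from either end. Store the same information for $w$, locating it among the ranks by binary search with the operations of Section 3.2. The test then takes constant time.

**Step 2: a tied point at a given level.** Let $\tau$ be the level of an old root. Call a vertex $y$ *low* if $\phi(g_y)\le\tau$, and *high* otherwise. The geodesic from $p$ to a low vertex is low, and the geodesic from $m$ to a high vertex is high. Both sets are therefore connected. So the edges between them form one dual path, running from the boundary arc $[p,m]$ to the complementary arc.

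For such an edge $e$, with low end $y$ and high end $y'$, define
$$w_e=\min\bigl(g_y-g_y(p)+\tau,\;g_{y'}-g_{y'}(m)\bigr).$$
Then $w_e(p)=\tau$ and $w_e(m)=0$. Edges of one strip give the same function on $\bar I$.

Each of the two boundary edges has an endpoint other than $p$ and $m$. At such an endpoint $w_e$ is $-W$ up to lower-order terms, and it is that small nowhere else. Hence the minimizers lie in $L$ for the first edge, and outside $L$ for the last.

Binary search among the end edges of the strips on this path. We obtain consecutive edges $e,e'$ whose reported minimizers are $l\in L$ and $x\notin L$. Put
$$w=\min\bigl(w_e-\mu(w_e),\;w_{e'}-\mu(w_{e'})\bigr).$$
If $e,e'$ are sides of one junction, then $w$ is a tied point of level $\tau$, and its type is the colour of $x$.

Otherwise $e,e'$ are the ends of one strip. If $x\in R$, then $w_{e'}$ is tied of type $R$. If $x\in O$, take the first edge of the strip whose point has a minimizer in $O$. Either it is $e$, and $w_e$ is tied, or the preceding point has minimizer $l$. In the latter case the displayed combination of these two adjacent points is tied of type $O$.

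In every case, $w$ agrees on $\bar I$, up to a constant, with a tied point of level $\tau$ and known type. That is all Step 1 requires.

The binary search needs random access to the strips on the path. As $\tau$ increases, each strip enters and leaves the path at most once, and the adjacency at each junction changes $O(1)$ times. Persistent balanced lists with split and concatenation therefore store all these paths in $\tilde O(n_I)$ time.

**Step 3: assembling the certificate.** Sort the levels of the old roots. A type-$O$ point serves all levels at most its own, and a type-$R$ point serves all levels at least its own. Binary search with Step 2 finds one of the following: type $R$ at the first level, type $O$ at the last level, or types $O$ and $R$ at consecutive levels, in that order. So at most two points serve all roots.

The test fails only if $g-w$ is constant on $[p,m]$. In that case
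$$\min_L(\omega+g)-g(m)=\omega(l)+w(l)-w(m),$$
and we store this number. Repeat the whole construction with $L$ and $R$ exchanged. If both tests fail, the two stored numbers tell us which of $\min_L(\omega+g)$ and $\min_R(\omega+g)$ is weakly larger. We exclude that colour. ∎

## 5. Searching with two disks

Take an in-disk and an out-disk, each with $\sigma$ terminals, of total size $N$. Let $D$ be a $\sigma\times\sigma$ matrix with finite diagonal. It is never stored. For an interval $J$, define
$$\delta_J(f,g)=\min_{i,j\in J}\bigl(f(i)+D(i,j)+g(j)\bigr).$$
The *node* of a pair $(i,j)$ is the smallest interval containing both indices. Add to $D(i,j)$ a tiny term identifying its node. Then all optimal pairs have the same node, and the optimal value determines it.

A *local solver* receives an interval $J$ and old vertices $u,v$. It returns a pair in $J\times J$ and an upper bound on its cost, possibly $\infty$. The bound must equal $\delta_J(f_u,g_v)$ whenever the node of the optimum is $J$.

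**Proposition 6.** Given a local solver running in $\tilde O(1)$ time, one can build in $\tilde O(N)$ time a structure of size $O(N\log N)$ that finds $\delta_{[1,\sigma]}(f_u,g_v)$ and an optimal pair. A query takes $O(\log N)$ time plus $O(\log N)$ solver calls, of which $O(1)$ are at leaves.

*Proof.* We build a structure for each interval $J$, bottom-up. Write $\delta=\delta_J$. For each non-leaf interval $I\subseteq J$, store two kinds of certificates, with weights infinite outside $J$.

* For each old $I$-root $\rho'$ of the out-disk, store an in-disk certificate with weights $\omega(i)=\min_{j\in J}(D(i,j)+g_{\rho'}(j))$.
* For each unexposed $I$-class of the in-disk, store an out-disk certificate with weights $\omega(j)=\min_{i\in J}(\hat f(i)+D(i,j))$.

A probe requires one, respectively $|Z|$, evaluations of $\delta$ at old vertices. Each evaluation uses the structures of the two children of $J$ and one solver call. The total time is thus $\tilde O(N)$. At the end we keep only the structure for $[1,\sigma]$.

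For a query, let $J^*$ be the node of the optimum. We descend one depth at a time, with at most two *live* intervals, initially $J$. We call the solver on every live interval. The invariant is that $J^*$ has already been live or is contained in a live interval.

Consider a live non-leaf $I$. Let $\rho,\rho'$ be the roots of $u,v$. Subtract $d(u,\rho)$ from $f_u$ and $d(\rho',v)$ from $g_v$. By (1) and Lemma 4,
$$\hat f\le f_u\le f_\rho,\qquad g_v\le g_{\rho'},\qquad\text{with equality on }I,\tag{2}$$
whenever $\hat f$ is defined.

First apply the certificate of $\rho'$ to $\rho$. If it says "not $I'$", then $J^*\not\subseteq I'$. Otherwise (2) would make $J^*$ the optimal node for $(f_\rho,g_{\rho'})$ too, contradicting the answer. So we replace $I$ by its other child.

If it says "inside", then $\hat f$ is defined, and $(\hat f,g_{\rho'})$ has an optimal pair with $i\in I$. By (2),
$$\delta(\hat f,g_{\rho'})\ge\delta(f_u,g_v).\tag{3}$$
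Now apply the certificate of the class of $\rho$ to $\rho'$.

* Suppose it says "not $I'$". If $J^*\subseteq I'$, then (2) and (3) would make $J^*$ the optimal node for $(\hat f,g_{\rho'})$, contradicting the answer. Again we keep only the other child.
* Suppose it says "inside". Then $(\hat f,g_v)$ has an optimal pair with $j\in I$, so
$$\delta(\hat f,g_{\rho'})\le\delta(\hat f,g_v)\le\delta(f_u,g_v).$$
By (3), these values are equal. Hence $J^*$ is the node of a pair with $j\in I$. It is therefore contained in $I$, or is an ancestor of $I$ and has been live. We discard the other live interval and keep both children of $I$.

At most two intervals are live at each depth, and each step takes constant time. ∎

**Proof of Theorem 2.** In each connected piece, apply the separator theorem to a shortest-path tree, remove the two paths, and recurse on the components. A geodesic from $u$ to $v$ meets a separator path $\pi$ of the last piece that contains it entirely. We may take it to follow $\pi$ between its first and last contacts.

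Cut the piece open along $\pi$. The resulting plane graph $H$ has two copies $i^0,i^1$ of the $i$th vertex of $\pi$, all on one face. The distance is
$$\min_{\epsilon,\epsilon'\in\{0,1\}}\ \min_i\ \bigl(d_H(u,i^\epsilon)+d_H(i^{\epsilon'},v)\bigr).$$
Each inner minimum is an instance of Proposition 6, on the components of $H$ containing the two copies, with $D$ zero on the diagonal and infinite elsewhere. The local solver takes $O(\log n)$ time at leaves and constant time elsewhere.

A query takes the minimum over the $O(\log n)$ pieces containing both vertices. Every finite value considered is the length of a walk. The pieces have total size $O(n\log n)$, which gives the bounds. ∎

## 6. Directed chords

From now on, graphs are connected and every edge has nonnegative lengths in both directions. A *chord* is a geodesic whose ends lie on a common face.

**Proposition 7.** Let $\pi$ be a chord of a plane digraph of size $N$. In $\tilde O(N)$ time one can build a structure of size $O(N\log^3N)$ that returns, in $O(\log^5N)$ time, the least length of a $u$–$v$ walk meeting $\pi$.

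### 6.1 The ladder

Cutting along $\pi$ gives two graphs $H^0,H^1$. Each has a copy of $\pi$ on its outer face, with terminals numbered in the direction of $\pi$. *Rung $i$* joins the two copies of terminal $i$ in both directions. Give all rungs the same tiny positive length, and then make geodesics unique. Let $G_J$ consist of $H^0$, $H^1$ and the rungs in $J$.

Suppose a walk uses rung $i$ and later rung $j\ge i$. We can shorten it by following a copy of $\pi$ from $i$ to $j$ and then using at most one rung. So geodesics in $G_J$ use rungs in decreasing order. The same holds for shortest walks required to visit a terminal of $J$.

Let $u\in H^\epsilon$ and $v\in H^{\epsilon'}$. We apply Proposition 6 to the in-disk of $H^\epsilon$ and the out-disk of $H^{\epsilon'}$, with the following matrix.

* $D(i,i)$ is $0$ if $\epsilon=\epsilon'$, and the length of rung $i$ otherwise.
* For $i>j$, $D(i,j)$ is the least length of a walk from $i^\epsilon$ to $j^{\epsilon'}$ that starts with rung $i$, ends with rung $j$, and uses rungs in decreasing order.
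* For $i<j$, $D(i,j)=\infty$.

Apart from the term identifying the node, $\delta_J$ is the least length of a $u$–$v$ walk in $G_J$ visiting a terminal of $J$. It remains to give a local solver. Leaves are immediate.

Fix a non-leaf $J$, and put $A=J^+$ and $B=J^-$. An optimal walk with node $J$ uses rungs of $A$ and then rungs of $B$. Between them it makes one *jump* within one side. We try both sides; call the chosen side $H$.

The terminals of $A$ in $H$ are *rows*, and those of $B$ in $H$ are *columns*. Renumber both as $1,2,\dots$, starting from the middle of $J$. For a row $a$ and a column $s$, use the following notation for the rest of this section:

* $M(a,s)=d_H(a,s)$, $\;f_z(s)=d_{G_A}(z,s)$, and $g_y(a)=d_{G_B}(a,y)$.
* $\alpha_z(a)$ is the least length of a walk in $G_A$ from $z$ that ends by entering $H$ along rung $a$.
* $\beta_y(s)$ is the least length of a walk in $G_B$ to $y$ that starts by leaving $H$ along rung $s$.
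* $r_z(s)$ is the last rung of the geodesic defining $f_z(s)$.
* $c_y(a)$ is the first rung of the geodesic defining $g_y(a)$.

The last two are $\infty$ if there is no rung. By uniqueness of geodesics,
$$\begin{aligned}f_z(s)&\le\alpha_z(a)+M(a,s),&&\text{with equality iff }a=r_z(s),\\ g_y(a)&\le M(a,s)+\beta_y(s),&&\text{with equality iff }s=c_y(a).\end{aligned}\tag{4}$$

**Reducing the size.** Let $n_J$ count the $J$-roots in the four disks of $H^0$ and $H^1$. The terminals of $J$ are roots. In each side, contract the in-disk $J$-classes of old vertices: delete the arcs leaving non-roots, and redirect each arc entering $y$ to the root $\rho$ of $y$, adding $d(y,\rho)$. Discard loops and merge parallel edges.

This gives plane minors of size $O(n_J)$. They preserve geodesics from roots to terminals of $J$, and keep that part of $\pi$ on the outer face. Each minor is computed from the one for the parent of $J$.

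Build $G_A$ from these minors, and build $G_B$ from the analogous out-disk minors. Replace $u,v$ by their $J$-roots. Make $G_A$ an in-disk whose terminals are the columns, and $G_B$ an out-disk whose terminals are the rows. Store the first and last rung of every connecting path from Section 3.2. Then $f,g,M,r,c$ can be evaluated in $O(\log N)$ time. So can $\alpha$ and $\beta$ in the equality cases of (4), which are the only values we compute.

**Monotonicity.** A path $\gamma$ in $H$ from row $a$ to column $s$ divides $H$ into two sides. A vertex of $H-\gamma$ is *under* $\gamma$ if it is on the side of the smaller rows and columns.

**Lemma 8.** The functions $r_z$ and $c_y$ are nondecreasing. If $r_z(s)=a<\infty$, then $z$ is neither on nor under the geodesic $\gamma$ from $a$ to $s$ in $H$.

*Proof.* In $G_A$, a path can enter or leave the set under $\gamma$ only through $\gamma$ or through a rung smaller than $a$. The geodesic from $z$ to $s$ is simple, uses no such rung, and reaches the other side of the ladder before $\gamma$. This proves the second claim.

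For $s'<s$, the geodesic from $z$ to $s'$ must therefore use a rung smaller than $a$ or meet $\gamma$. In the latter case it uses rung $a$, by uniqueness. Rungs decrease along it, so $r_z(s')\le a$. The argument for $c_y$ is symmetric. ∎

### 6.2 Links

For given $u,v$, put $\Phi=\alpha_u+g_v$ on rows and $\Psi=f_u+\beta_v$ on columns. A *link* is a pair $(a,s)$ with $r_u(s)=a$ and $c_v(a)=s$. Links form a chain, strictly increasing in both coordinates. By (4), whenever the arguments are finite,
$$\Phi(a)\ge\Psi(c_v(a)),\qquad\Psi(s)\ge\Phi(r_u(s)),\tag{5}$$
with equality exactly at links. We call the common value the *cost* of the link.

Bounds $(a_0,s_0)$ are *admissible* if $c_v(a_0)$ and $r_u(s_0)$ are finite. A link $(a^*,s^*)$ is *good* for these bounds if $a^*$ is the largest minimizer of $\Phi$ on $[1,a_0]$ and $s^*$ is the largest minimizer of $\Psi$ on $[1,s_0]$.

**Lemma 9.** In $\tilde O(n_J)$ time one can build a structure of size $O(n_J\log^2N)$ with the following property. Given $u,v$ and admissible bounds, it produces in $O(\log^4N)$ time a list of links containing the good link, if there is one.

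*Proof of Proposition 7 from Lemma 9.* Use the largest admissible bounds. Each link describes a walk with decreasing rungs, the first in $A$ and the last in $B$. The solver returns the least listed cost, together with these two rungs.

Suppose the optimum has node $J$, has length $\delta$, and jumps from $a$ to $s$ in $H$. All values of $\Phi$ and $\Psi$ are lengths of walks visiting a terminal of $J$, so they are at least $\delta$. Also, $\alpha_u(a)+M(a,s)+\beta_v(s)\le\delta$. By (4), $(a,s)$ is a link of cost $\delta$. By (5), every minimizer of $\Phi$ or $\Psi$ within the bounds belongs to a link of cost $\delta$. The last such link is good, so the solver is correct.

Since $\sum_Jn_J=O(N\log N)$, Proposition 6 gives the stated bounds. ∎

### 6.3 Proof of Lemma 9: the search

Split $[1,a_0]$ and $[1,s_0]$ into $O(\log N)$ intervals of the row and column trees. The monotone function $r_u$ meets only $O(\log N)$ of the resulting rectangles. We search each separately.

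A search keeps a current rectangle $X\times Y$ and at most one pending rectangle, whose rows are all smaller than $\min X$. Let $\rho$ be the $Y$-root of $u$, and $\rho'$ the $X$-root of $v$. A step has three parts.

**(a)** List the link in row $r_u(\max Y)$ and the link in column $c_v(\max X)$, if they exist. If $X$ or $Y$ is a singleton, this rectangle is finished and we resume the pending one.

Every other link $(a,s)$ in the rectangle has $r_\rho(s)=a$ and $c_{\rho'}(a)=s$. Indeed, if $r_\rho(s)$ is finite, it equals $r_u(s)$. If it is infinite, then both $r_u(s)$ and $r_u(\max Y)$ are the last rung before $\rho$, so the link was listed. The other equality is symmetric.

**(b)** Put $m_X=\min X^+$, $m_Y=\min Y^+$ and $h=r_\rho(\min Y)$. Check that
$$r_\rho(m_Y)\in X,\qquad c_{\rho'}(m_X)\in Y,\qquad h<m_X.\tag{6}$$
If a condition fails, monotonicity shows that one half of $Y$ or of $X$ contains no unlisted link of the rectangle. Discard that half and end the step.

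**(c)** Otherwise we use two certificates. Unspecified weights are infinite. We perturb the weights by tiny terms so that "a minimizer" in Lemma 5 means the largest one.

The first certificate is for $Y$ in the in-disk. Its weights $\eta$ equal $\beta_{\rho'}$ on $c_{\rho'}([1,\max X])\cap[1,\max Y]$. Apply it to $\rho$. If it excludes a half of $Y$, discard that half and end the step.

If it says "inside", the class of $\rho$ is unexposed, so $Z$, $\kappa$ and $\hat f$ are defined. The second certificate is for $X$ in the out-disk. Its weights $\zeta$ are the pointwise minimum of:

* $\alpha_\rho$ on $r_\rho([1,\max Y])\cap[1,\max X]$;
* $\alpha_z+\kappa(z)$ on $r_z([1,\max Y])\cap[1,h]$, for each $z\in Z$;
* the single value $\kappa(z)$ at row $z$, for each $z\in Z$ that is itself a row at most $h$.

Apply it to $\rho'$. If it excludes a half of $X$, discard that half. If it says "inside", replace the pending rectangle by $X^-\times Y$ and continue with $X^+\times Y$.

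**Cost.** A step takes $O(\log N)$ time and decreases the sum of the heights of $X$ and $Y$. Each resumed rectangle has a smaller sum than the rectangle at which the preceding descent began. So one search has $O(\log^2N)$ steps, and the total time is $O(\log^4N)$.

By (6), a pair $(X,\rho')$ needs certificates only for the $O(\log N)$ intervals $Y$ containing $c_{\rho'}(m_X)$. The same bound holds for $(Y,\rho)$. So there are $O(n_J\log^2N)$ certificates.

### 6.4 Correctness of part (c)

Subtract $d(u,\rho)$ from $f_u$ and $\alpha_u$, and subtract $d(\rho',v)$ from $g_v$ and $\beta_v$. Then:

* $\hat f\le f_u\le f_\rho$, with equality on $Y$;
* $g_v\le g_{\rho'}$, with equality on $X$;
* $\eta\ge\beta_v$, and $\zeta(a)\ge\alpha_u(a)$ for $a>h$.

Let $(a^*,s^*)$ be the good link, and let $\lambda$ be its cost.

**Discarding a half is safe.** Suppose the good link is unlisted and lies in $X\times Y$. We have $f_\rho+\eta\ge\Psi$, with equality at $s^*$ by (a) and (4). So $s^*$ is the largest minimizer of $f_\rho+\eta$, and the first certificate does not exclude it.

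If the first answer is "inside", then $\hat f+\eta$ attains its minimum in $Y$, where it is at least $\Psi$. Hence $\hat f+\eta\ge\lambda$ everywhere. Now consider $\zeta+g_{\rho'}$.

* At $a^*$, its value is at most $\lambda$.
* At $a>a^*\ge h$, its value is infinite or at least $\Phi(a)>\lambda$.
* At $a\le a^*$, put $s=c_{\rho'}(a)\le s^*$. The value is $\zeta(a)+M(a,s)+\eta(s)\ge\hat f(s)+\eta(s)\ge\lambda$.

So $a^*$ is its largest minimizer, and the second certificate does not exclude it. We used the inequality
$$\zeta(a)+M(a,s)\ge\hat f(s),\tag{7}$$
which holds for each term in the definition of $\zeta$.

**An upper bound.** We next show that
$$\min_a\bigl(\zeta(a)+M(a,s)\bigr)\le f_u(s)\qquad\text{for all }s<m_Y.\tag{8}$$
For $s\in Y$, take $a=r_\rho(s)$. For $s<y_0:=\min Y$, Lemma 4 gives $z\in Z$ with $f_z(s)+\kappa(z)\le f_u(s)$. If $r_z(s)\le h$, take $a=r_z(s)$.

Otherwise, let $\gamma$ be the geodesic from $h$ to $y_0$ in $H$. Let $\gamma'$ be the part of the geodesic from $z$ to $s$ after its last rung, or the whole geodesic if it has no rung. If $\gamma'$ meets $\gamma$, exchanging their tails gives
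$$f_z(s)+f_\rho(y_0)\ge f_z(y_0)+\alpha_\rho(h)+M(h,s).$$
Since $f_z(y_0)+\kappa(z)\ge f_\rho(y_0)$, the row $a=h$ works.

If $\gamma'$ avoids $\gamma$, it lies under $\gamma$. It cannot start at a row greater than $h$, so it is the whole geodesic and $z$ is under $\gamma$. Now $z$ shares a triangle with a member of the class of $\rho$. By Lemma 8, that member is neither on nor under $\gamma$.

No edge between old vertices was added in the outer face of $G_A$. So the edge joining these two vertices is a rung, or a diagonal of the quadrilateral between consecutive rungs. Thus $z$ is itself a row smaller than $h$, and $a=z$ works. This proves (8).

**Dropping the pending rectangle is safe.** Suppose both answers are "inside" and $a^*<\min X$. By (6) and monotonicity, $s^*<m_Y$. By (8) and (4), $\min(\zeta+g_v)\le\lambda$. The second answer therefore gives $a\in X$ with $\zeta(a)+g_v(a)\le\lambda$.

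If $a>h$, then $\Phi(a)\le\lambda$. This contradicts $a>a^*$.

If $a\le h$, then $a<m_X$, so $s=c_{\rho'}(a)\le\max Y$ by (6). By (7), $\hat f(s)+\eta(s)\le\lambda$. The first answer then gives $s'\in Y$ with $\Psi(s')\le\lambda$. Hence $s^*\ge s'\ge\min Y$, and $a^*=r_u(s^*)\ge h\ge a\ge\min X$. This is again a contradiction.

### 6.5 Building the certificates

We build the certificates in increasing order of $\max X+\max Y$. A probe reduces to $O(|Z|)$ direct evaluations and instances of the following task, or to one instance of its mirror image:

> Given $u,v$ and $t\le\max Y$ with $r_u(t)\le\max X$, find the largest minimizer of $\Phi$ on $r_u([1,t])$, and its value.

Evaluate the row $r_u(t)$ directly. The other rows are of two kinds.

*Rows with $c_v(a)=\infty$.* Let $a_1<a_2<a_3$ be such rows, with $a_2=r_u(s)$. For some $i\in\{1,3\}$, the geodesic from $a_i$ to $v$, which lies in $H$, meets the geodesic from $a_2$ to $s$ in $H$. Thus
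$$g_v(a_2)+M(a_i,s)\le g_v(a_i)+M(a_2,s).$$
Adding the strict inequality $\alpha_u(a_2)+M(a_2,s)<\alpha_u(a_i)+M(a_i,s)$ from (4) gives $\Phi(a_2)<\Phi(a_i)$. So on these rows $\Phi$ strictly decreases and then strictly increases, with at most two minimizers. Binary search finds them. A further binary search on $r_u$ supplies the next distinct row whenever it is needed.

*Rows with $c_v(a)<\infty$.* Let $s_0<t$ be the largest column for which $a_0=r_u(s_0)$ is such a row. Let $a^*$ be the largest minimizer of $\Phi$ on all of $[1,a_0]$. We claim that $a^*=a_0$, or else $(a^*,s^*)$ is good for $(a_0,s_0)$, where $s^*=c_v(a^*)$.

Suppose $a^*<a_0$. If $s^*>s_0$, the paths in $H$ from $a^*$ to $s^*$ and from $a_0$ to $s_0$ meet, so
$$M(a_0,s^*)+M(a^*,s_0)\le M(a^*,s^*)+M(a_0,s_0).$$
With (4) at column $s_0$, this gives $\Phi(a_0)<\Phi(a^*)$, a contradiction. So $s^*\le s_0$.

For every $s\le s_0$, (5) gives $\Psi(s)\ge\Phi(r_u(s))\ge\Phi(a^*)\ge\Psi(s^*)$. Taking $s=s^*$ shows that $(a^*,s^*)$ is a link. Any minimizer $s$ of $\Psi$ on $[1,s_0]$ belongs to a link with row at most $a^*$, so $s\le s^*$. This proves the claim.

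In either case $a^*\in r_u([1,s_0])$. We find it by comparing row $a_0$ with the links within the bounds listed by the search for $(a_0,s_0)$. Since $a_0\le\max X$ and $s_0<\max Y$, that search uses only certificates already built.

Each task takes $\tilde O(1)$ time, and the sets $Z$ have total size $\tilde O(n_J)$. This completes the proof of Lemma 9. ∎

## 7. From chords to arbitrary geodesics

**Proposition 10.** Let $\pi$ be a geodesic in a plane digraph $G$ of size $N$ with unique geodesics. In $\tilde O(N)$ time one can build a structure of size $O(N\log^4N)$ that returns an upper bound on $d(u,v)$ in $O(\log^6N)$ time. The bound is exact whenever the geodesic $\Pi$ from $u$ to $v$ meets $\pi$.

*Proof.* Choose faces $F_0,F_1$ incident to the first and last vertices of $\pi$. If they coincide, use Proposition 7. Otherwise, puncture the sphere in both faces, and consider the universal cover of the resulting annulus. Let $\bar\pi$ be the geodesic from the last vertex of $\pi$ to the first.

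The lifts $\pi_k$, $k\in\mathbb Z$, are disjoint and linearly ordered, and each separates the cover. Call $\Pi$ *tame for $\pi$* if a lift of $\Pi$ meets at most nine of them. Define tameness for $\bar\pi$ in the same way.

The part of the cover between $\pi_{-9}$ and $\pi_9$ is a plane graph of size $O(N)$, in which $\pi_0$ is a chord. Apply Proposition 7 to it, and query all $O(1)$ pairs of lifts of $u,v$. This handles every geodesic that meets $\pi$ and is tame for $\pi$. Do the same for $\bar\pi$.

**Every geodesic is tame for $\pi$ or for $\bar\pi$.** A *contact* of $\Pi$ with $\pi$ is a maximal common subpath. By uniqueness, the contacts occur in opposite orders on the two paths. The part of $\Pi$ between consecutive contacts forms a simple cycle with a subpath of $\pi$. Call that part a *turn* if this cycle separates $F_0$ from $F_1$. Equivalently, its lift joins two different, consecutive lifts of $\pi$.

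The *span* of a turn consists of the turn and its two contacts. The path $\Pi$ meets the turn's cycle exactly in the span. Earlier contacts lie on the $F_1$ side of the cycle, and later contacts lie on the $F_0$ side. So for a turn that is neither first nor last, the cycle separates $\{u,F_1\}$ from $\{v,F_0\}$. For such a turn relative to $\bar\pi$, the cycle separates $\{u,F_0\}$ from $\{v,F_1\}$.

Suppose $\Pi$ is tame for neither path. Then it has at least nine turns of each kind. For each kind, the second, fourth, sixth and eighth turns have disjoint spans. Take the first two of these from the kind whose second selected span ends earlier, and the last two from the other kind. The four chosen spans are pairwise disjoint.

Call their cycles $C_1,C_2$, in order along $\pi$, and $\bar C_1,\bar C_2$, in order along $\bar\pi$. The cycles $C_i$ and $\bar C_i$ together separate $u,v,F_0,F_1$ pairwise, so they share a vertex $z_i$. As the spans are disjoint, $z_i\notin\Pi$. Hence $z_i$ lies on both $\pi$ and $\bar\pi$.

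Now $z_1$ precedes $z_2$ on both geodesics, so they share the subpath between these vertices. That subpath reaches $\Pi$ before leaving $C_1$, and also before leaving $\bar C_1$. Its first vertex on $\Pi$ therefore belongs to two disjoint spans, a contradiction.

**The remaining geodesics.** If $\Pi$ meets $\pi$ and has not been handled, it is not tame for $\pi$. So it is tame for $\bar\pi$, and therefore avoids $\bar\pi$.

Let $E_1,\dots,E_t$ be the turns of $\pi$ relative to $\bar\pi$, in order, with their end vertices deleted. The cycle of $E_i$ separates the vertices of $\pi-\bar\pi$ before $E_i$ from those after it.

The path $\Pi$ must meet some $E_i$. Otherwise it avoids all these cycles, so it meets $\pi$ only within one subpath $\pi'$ containing no turn. A lift of $\pi'$ meets only one lift of $\bar\pi$, while a lift of $\Pi$ lies between two consecutive lifts of $\bar\pi$. It would then meet at most two lifts of $\pi'$, and $\Pi$ would be tame for $\pi$.

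Each nonempty $E_i$ is a chord of its component of $G-\bar\pi$, because both ends lie on the face that contained $\bar\pi$. Apply Proposition 7 to the median $E_i$, delete it, and recurse on the two sides of its cycle. The recursion has depth $O(\log N)$, and the graphs at each depth are disjoint. A query consults those containing both $u$ and $v$. The first $E_i$ in this recursion that $\Pi$ meets gives the exact distance.

Every finite value returned is the length of a walk in $G$, and the bounds follow from Proposition 7. ∎

**Proof of Theorem 1.** Make the lengths nonnegative by reweighting. Add missing reverse arcs with a huge length, and make geodesics unique. Every connected induced subgraph is now strongly connected.

Use the separator recursion from the proof of Theorem 2, with directed shortest-path trees. Apply Proposition 10 to both separator paths of every piece. A query returns the minimum over the $O(\log n)$ pieces containing both vertices. This is exact, because a geodesic meets a separator path of the last piece containing it entirely.

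A huge or infinite answer means that $v$ is unreachable from $u$. Otherwise we drop the tiny coordinates and undo the reweighting. The pieces have total size $O(n\log n)$, so the space is $O(n\log^5n)$, the query time is $O(\log^7n)$, and the preprocessing time is $\tilde O(n)$. ∎
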